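# Group laws and affine actions on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brum, Matte Bon, Rivas and Triestino proved that an action of a finitely generated virtually solvable group on the line is affine at infinity, and that a $C^1$ action of such a group on $[0,1]$ is semi-conjugate to an affine action. We prove both theorems for every finitely generated group that satisfies a non-trivial law. In particular, left-orderable groups satisfying a law are locally indicable, which answers a question of Navas. We also extend their horograding theorem to groups having an ascending normal series whose factors contain no free subsemigroup.

## 1. Introduction

All actions on intervals preserve orientation. An action is *irreducible* if it has no interior global fixed point. Two irreducible actions are *semi-conjugate* if there is a monotone equivariant map between them. We write $\mathrm{Aff}=\{x\mapsto ax+b: a>0\}$.

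A group *satisfies a law* if some non-trivial element of a free group vanishes identically on it. "Free subsemigroup" means free on two generators, and "eventually" means for all sufficiently large $x$.

An action on $\mathbb R$ is *laminar* if it preserves a closed family of bounded open intervals that cover $\mathbb R$ and are pairwise nested or disjoint. It is *horograded* by an action $j$ on $\mathbb R$ if some such family has an inclusion-monotone map to $\mathbb R$ intertwining the action with $j$.

### Known results

Let $G$ be finitely generated and **virtually solvable**. Brum, Matte Bon, Rivas and Triestino [BMRT] proved the following.

* **(A)** Every irreducible $C^1$ action of $G$ on $[0,1]$ is semi-conjugate to an affine action.
* **(B)** Every irreducible action of $G$ on $\mathbb R$ is semi-conjugate, at the level of germs at $+\infty$, to a unique affine action. For a minimal non-affine action, the same affine action describes both ends.
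* **(D)** Every minimal action of $G$ on $\mathbb R$ is either conjugate to an affine action, or laminar and horograded by a minimal or cyclic action of $G/\mathrm{Fit}(G)$.

These results built on work of Plante [P], of Navas in class $C^2$ [N1], and of Bonatti, Monteverde, Navas and Rivas [BMNR]. To my knowledge they have not been extended to a larger class of groups, apart from the classical case of groups with no free subsemigroup, whose actions are semi-conjugate to translation actions. The recent paper [BGM] treats larger classes, but addresses a different question, the Borel classifiability of actions.

Much less was known for general laws. Navas showed by ping-pong that a law forbids long "resilient" configurations ([N2], [DNR, §4.1]). Left-orderable amenable groups are locally indicable [WM]. The same assertion for groups with a law is recorded as open in [N2]. Whether left-orderable $n$-Engel groups are nilpotent is asked in [BGKM] and [DNR].

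### New results

We replace "virtually solvable" in (A) and (B) by "satisfies a law".

**Theorem 1.** *Let $G$ be a finitely generated group that satisfies a law and acts irreducibly on $\mathbb R$.*

1. *There are an irreducible action $\psi:G\to\mathrm{Aff}$ and a non-decreasing map $h:\mathbb R\to\mathbb R$, tending to $+\infty$ at $+\infty$, such that for every $g\in G$*
$$h(gx)=\psi(g)h(x)\quad\text{eventually.}$$
*The action $\psi$ is unique up to conjugation in $\mathrm{Aff}$.*

2. *Suppose the action is minimal and not conjugate to an affine action. Then:*
   * *$\ker\psi$ acts non-trivially, and each finite subset of it has common fixed points accumulating at both ends;*
   * *if $g\notin\ker\psi$, then $g$ or $g^{-1}$ moves all points outside a compact interval away from that interval;*
   * *there is a non-increasing map $h_-$, tending to $+\infty$ at $-\infty$, such that every $g$ satisfies $h_-(gx)=\psi(g)h_-(x)$ near $-\infty$, with the same $\psi$.*

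**Theorem 2.** *Every irreducible action $G\to\mathrm{Diff}^1_+([0,1])$ of a finitely generated group satisfying a law is semi-conjugate on $(0,1)$ to an affine action. If that affine action is non-abelian, the two actions are conjugate.*

**Corollary 3.** *Every left-orderable group satisfying a law is locally indicable. Every left-orderable $n$-Engel group is nilpotent.*

We also weaken the hypothesis of (D) and strengthen its conclusion.

**Theorem 4.** *Let $G$ be finitely generated. Suppose that every non-trivial quotient of $G$ has a non-trivial normal subgroup with no free subsemigroup. Let $M\trianglelefteq G$ have no free subsemigroup. Then every minimal action of $G$ on $\mathbb R$ is either conjugate to an affine action, or laminar and horograded by a minimal or cyclic action of $G/M$.*

Virtually solvable groups satisfy the hypotheses of all three theorems, and $M=\mathrm{Fit}(G)$ is allowed. So (A), (B) and (D) are special cases. Section 7 gives a group that satisfies all these hypotheses, acts faithfully and minimally on $\mathbb R$, and is not virtually solvable.

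Theorems 1 and 2 are the main contribution. The proofs in [BMRT] start from an abelian normal subgroup and use induction on the Fitting length. An arbitrary law provides neither, so our proofs are different and do not use (D). Theorem 4, by contrast, is a short adaptation of the tree method of [BMRT]. I do not prove that the actions in Theorem 1(2) are laminar for every law.

## 2. What a law forbids

In Sections 2–4 we replace the group by its image, so $G\le\mathrm{Homeo}_+(\mathbb R)$ satisfies a law. We write $\operatorname{supp}g=\mathbb R\setminus\operatorname{Fix}g$.

Free groups of finite rank embed in $F_2$, so we may take a law in two variables. After conjugating it by a power of $X$, it has the form
$$w=X^{k_0}Y^{l_1}X^{k_1}\cdots Y^{l_r}X^{k_r}$$
with all exponents non-zero. Let $s=2r+1$ be its number of syllables, and put $\kappa=2s+1$.

The first lemma is an ordered analogue of B. H. Neumann's separation lemma. It does not use the law.

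**Lemma 2.1.** *Let $A\le\mathrm{Homeo}_+(\mathbb R)$, and let $K$ be a compact set disjoint from $\operatorname{Fix}A$. Then some $a\in A$ satisfies $a^kK\cap K=\emptyset$ for all $k\ne0$.*

*Proof.* The set $K$ meets finitely many components $I_1,\dots,I_q$ of $\mathbb R\setminus\operatorname{Fix}A$, and each of these is $A$-invariant. Enlarge $K$ so that each $K_j=K\cap I_j$ is a compact interval. It suffices to get $aK\cap K=\emptyset$, since the intervals $a^kK_j$ are then disjoint and monotonically ordered.

We use induction on $q$, the case $q=0$ being trivial. As $A$ has no fixed point in $I_q$, some $f\in A$ sends $K_q$ entirely to its right. Put $K'=K\setminus K_q$. By induction, some $g\in A$ moves $K'\cup fK'$ off itself. Then both $f^{-1}g$ and $gf$ move $K'$ off itself.

If $gK_q\cap fK_q=\emptyset$, take $a=f^{-1}g$. Otherwise $gK_q$ contains a point to the right of $K_q$, and $gfK_q$ lies to the right of $gK_q$. In that case take $a=gf$. ∎

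The next lemma is a local ping-pong argument in the spirit of [N2]. It is essential that it applies to arbitrary subgroups, with a bound independent of their numbers of generators.

**Lemma 2.2.** *Suppose $A,B\le G$ have no common fixed point in an interval $J$. Then there are no points $p_0<\dots<p_\kappa$ in $J$ fixed alternately by $A$ and $B$.*

*Consequently, $J$ does not contain $\kappa+1$ compact intervals with disjoint interiors, each meeting both $\operatorname{Fix}A$ and $\operatorname{Fix}B$.*

*Proof.* Suppose such points exist, and let $W=[p_0,p_\kappa]$. The sets $W\cap\operatorname{Fix}A$ and $W\cap\operatorname{Fix}B$ are compact and disjoint. So we can write $W=K_A\cup K_B$, with $K_A$ compact and disjoint from $\operatorname{Fix}A$, and $K_B$ compact and disjoint from $\operatorname{Fix}B$. Choose $a\in A$ and $b\in B$ for these sets by Lemma 2.1.

For $1\le i\le j\le\kappa-1$, an element of $A\cup B$ fixes one of $p_{i-1},p_i$ and one of $p_j,p_{j+1}$. Hence it maps $[p_i,p_j]$ into $[p_{i-1},p_{j+1}]$.

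Let $p\in\{p_s,p_{s+1}\}$ be the point fixed by $B$, so that $p\in K_A$. Apply the $s$ syllables of $w(a,b)$ successively to $p$. By the previous paragraph, the trajectory stays in $W$. Each power of $a$ therefore moves it from $K_A$ to $W\setminus K_A\subset K_B$, and each power of $b$ moves it from $K_B$ to $W\setminus K_B\subset K_A$. The last syllable is a power of $a$, so $w(a,b)p\ne p$. This contradicts the law.

For the last assertion, choose fixed points of $A$ and $B$ alternately from the successive intervals. ∎

**Lemma 2.3.** *Let $f,g\in G$, and suppose $fx>x$ on an interval $J$.*

* *(a) $J$ does not contain $\kappa+1$ compact intervals with disjoint interiors, each containing points $x,y$ with $gx\le x$ and $gy\ge fy$.*
* *(b) At most $2\kappa$ bounded components $I$ of $\operatorname{supp}g$ with $\overline I\subset J$ satisfy $fI\cap I\neq\emptyset$.*

*Proof.* (a) Each such interval contains a fixed point of $g$ and a fixed point of $f^{-1}g$. These two elements have no common fixed point in $J$, so Lemma 2.2 applies.

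(b) Otherwise, after possibly inverting $g$, we have $gx>x$ on $\kappa+1$ of these components. A large power of $g$ fixes their endpoints and sends a point $y$ of each beyond $fy$. This contradicts (a). ∎

Call an element or a subgroup *$L$-short* on $[R,\infty)$ if its fixed set meets every closed interval of length $L$ in that ray.

**Lemma 2.4.** *If every element of a set $\Sigma\subset G$ is $1$-short on $[R,\infty)$, then $\Sigma$ has a common fixed point in $[R,\infty)$.*

*Proof.* By Lemma 2.2, two $L$-short subgroups generate a $(\kappa+1)L$-short subgroup. So any $\kappa$ elements of $\Sigma$ have a common fixed point in $D=[R,R+(\kappa+1)^\kappa]$.

Suppose $\Sigma$ has no common fixed point in $D$. By compactness there is a minimal finite subset $\{g_1,\dots,g_q\}$ with none, and $q\ge\kappa+1$. By minimality, for each $i$ there is $p_i\in D$ that is moved by $g_i$ and fixed by all the other $g_j$. These points are distinct, and we renumber so that $p_1<\dots<p_q$. The groups $\langle g_i:i\text{ even}\rangle$ and $\langle g_i:i\text{ odd}\rangle$ now contradict Lemma 2.2. ∎

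## 3. The germ at infinity

Assume from now on that $G$ is finitely generated and irreducible. Put
$$N=\{g\in G:\operatorname{Fix}g\text{ is unbounded above}\},$$
and write $f\prec g$ if $fx<gx$ eventually.

**Lemma 3.1.** *Every finite subset of $N$ has a common fixed set that is unbounded above. The set $N$ is a proper normal subgroup, and $\prec$ induces a bi-invariant total order on $G/N$.*

*Proof.* If $\operatorname{Fix}A$ and $\operatorname{Fix}B$ are unbounded above, then so is their intersection, by Lemma 2.2 applied to rays. The first assertion follows by induction. Hence $N$ is a subgroup, and it is clearly normal. It is proper because $G$ is finitely generated and irreducible.

The set $P=\{g:g\succ1\}$ is a conjugation-invariant semigroup, and $G=P\sqcup N\sqcup P^{-1}$. If $g\in P$ and $u\in N$, then $gu\notin N$, and $gux=gx>x$ at large fixed points $x$ of $u$. Thus $PN=P$, and $P$ defines the required order. ∎

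*Proof of Corollary 3.* A non-trivial finitely generated left-orderable group acts faithfully and irreducibly on $\mathbb R$. If it satisfies a law, Lemma 3.1 gives it a non-trivial finitely generated bi-ordered quotient. Such a quotient maps onto $\mathbb Z$. (See [DNR] for these two standard facts.) This proves local indicability.

Locally indicable groups are torsion-free and locally graded. Locally graded $n$-Engel groups are locally nilpotent [KR], and torsion-free locally nilpotent $n$-Engel groups are nilpotent [Z]. ∎

For $t\succ1$, a *$t$-coordinate* is an increasing reparametrisation of $\mathbb R$ in which $tx=x+1$ for $x\ge0$. Write $f\ll g$ if $f^n\prec g$ for all $n\in\mathbb Z$. For $g\succ1$, the elements $f\ll g$ form a subgroup, by bi-invariance.

**Lemma 3.2.** *If $1\prec g_1\ll\dots\ll g_k\ll t$, then $k\le\kappa+1$.*

*Proof.* Work in a $t$-coordinate. Choose $R\ge0$ with $|g_i^{\pm1}x-x|\le1$ for all $i$ and all $x\ge R$. Starting from $f_0=1$, we construct $f_j\in\langle g_1,\dots,g_j\rangle$ and points $R+k<y_1<\dots<y_j$ such that
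$$(-1)^i(f_jy_i-y_i)\ge k+1-j\qquad(1\le i\le j).$$

Given $f_{j-1}$, put $f=g_j^{(-1)^j}f_{j-1}$. By monotonicity and the choice of $R$, the map $f$ satisfies the required inequalities for $i<j$. So do all its positive powers.

Since $f_{j-1}\ll g_j$, the sign of $fx-x$ is eventually $(-1)^j$. Choose $y_j$ large enough that this sign holds on $[y_j-k,\infty)$. Let $f_j$ be a positive power of $f$ moving $y_j$ by at least $k$. This completes the construction.

Now apply Lemma 2.3(a) to $t$, $f_k$ and the $k-1$ intervals $[y_i,y_{i+1}]$. ∎

Thus $G/N$ has finitely many Archimedean classes. It therefore has a smallest non-trivial convex subgroup $C/N$, which is normal and Archimedean. By Hölder's theorem there is an order-preserving homomorphism $\tau:C\to\mathbb R$ with kernel $N$, unique up to a positive factor. Hence there is a homomorphism $\lambda:G\to\mathbb R_{>0}$ with
$$\tau(gcg^{-1})=\lambda(g)\tau(c).$$

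Normalise $\tau$ so that $\tau(C)$ is either $\mathbb Z$ or a dense subgroup containing $1$. Choose $t\in C$ with $\tau(t)=1$, and work in a $t$-coordinate. We construct $h$ and $\psi$ in each case.

### The case $\tau(C)=\mathbb Z$

Let $U\subset N$ be finite. By Lemma 2.3(b) with $f=t$, all elements of $U$ are $1$-short on some ray $[R,\infty)$ with $R\ge0$. The elements $t^{-n}ut^n$, for $u\in U$ and $n\ge0$, are $1$-short on the same ray. Lemma 2.4 gives a point $z\ge0$ such that
$$u(z+n)=z+n\qquad(u\in U,\ n\ge0).\tag{3.1}$$

We claim that $G=C$. Let $g\in G$. Since $\lambda(g)\mathbb Z=\mathbb Z$, we have $gtg^{-1}=tu$ for some $u\in N$. Take $z$ as in (3.1) for $U=\{u\}$. Increasing $z$ by an integer, we may assume $y=g^{-1}z\ge0$. Then
$$g(y+n)=(tu)^nz=z+n\qquad(n\ge0).$$
So $g$ has bounded displacement along a sequence tending to $+\infty$. Hence $t^{-m}\prec g\prec t^m$ for some $m$, and $g\in C$.

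It follows that $G=\langle t,U\rangle$ for some finite $U\subset N$. Take $z$ as in (3.1) and put $h(x)=\lfloor x-z\rfloor$. The identity $h(gx)=h(x)+\tau(g)$ holds eventually for each generator, and hence for each $g\in G$. Let $\psi(g)$ be the translation by $\tau(g)$.

### The case where $\tau(C)$ is dense

Fix a non-principal ultrafilter on $\mathbb N$. "Almost all $k$" refers to this ultrafilter. For $x\ge0$ put
$$h(x)=\sup\{\tau(c):c\in C,\ c(k)\le x+k\text{ for almost all }k\},$$
and put $h=0$ on $(-\infty,0)$. Then $h$ is finite and non-decreasing, $h(0)=0$, and $h(x+1)=h(x)+1$ for $x\ge0$.

If $\tau(c)<h(x)$, then $c(k)<x+k$ for almost all $k$. If $\tau(c)>h(x)$, then $c(k)>x+k$ for almost all $k$. More generally, for $x,y\ge0$ and $c\in C$,
$$
\begin{aligned}
\tau(c)<h(y)-h(x)&\ \Longrightarrow\ c(x+k)<y+k\ \text{ for almost all }k,\\
\tau(c)>h(y)-h(x)&\ \Longrightarrow\ c(x+k)>y+k\ \text{ for almost all }k.
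\end{aligned}\tag{3.2}
$$
For the first line, use density to choose $c'$ with $h(x)<\tau(c')<h(y)-\tau(c)$. Then $c(x+k)<cc'(k)<y+k$ for almost all $k$. The second line is symmetric.

*Step 1: if $u\in N$, then $h$ is constant on all components of $\operatorname{supp}u$ sufficiently far to the right. In particular, $h(ux)=h(x)$ eventually.*

Otherwise there are $2\kappa+1$ components in $[0,\infty)$, necessarily bounded, containing points $x_i<y_i$ with $h(x_i)<h(y_i)$. Choose $c\in C$ with
$$0<\tau(c)<\min_i\bigl(h(y_i)-h(x_i)\bigr).$$
By (3.2), for a suitable large $k$ the element $f=t^{-k}ct^k$ satisfies $fx>x$ on $[0,\infty)$ and $fx_i<y_i$ for all $i$. This contradicts Lemma 2.3(b).

*Step 2: $h$ is continuous on $(0,\infty)$.*

Suppose $h$ jumps at $z>0$, and hence at every $z+k$. By Step 1, each $u\in N$ fixes $z+k$ for all large $k$.

Let $c\in C$ with $\tau(c)>0$, and write $ct=tcu$ with $u\in N$. Then $c(z+k+1)=c(z+k)+1$ for large $k$. So there is $y>z$ with $c(z+k)=y+k$ for large $k$, and (3.2) gives $h(y)=h(z)+\tau(c)$. Thus the image of $h$ is dense in $[h(z),\infty)$. This contradicts the jump at $z+1$.

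*Step 3: if $c\in C$, then $h(cx)=h(x)+\tau(c)$ eventually.*

Write $ct=utc$ with $u\in N$. By Step 1 there is $R\ge0$ such that $h(c(x+1))=h(cx)+1$ and $cx\ge2$ for all $x\ge R$. Fix such an $x$ and put $r=h(cx)$. Then $h(c(x+k))=r+k$ for all $k\ge0$.

If $y\ge0$ and $h(y)>r$, it follows that $c(x+k)<y+k$ for all $k$. So $\tau(c)\le h(y)-h(x)$ by (3.2). Likewise, $h(y)<r$ implies $\tau(c)\ge h(y)-h(x)$. By Step 2, $h$ takes values arbitrarily close to $r$ on both sides. Hence $\tau(c)=r-h(x)$.

*Step 4: construction of $\psi$.*

Let $g\in G$ and put $\tilde h=\lambda(g)^{-1}h\circ g$. Step 3, applied to $gcg^{-1}$, shows that $\tilde h(cx)=\tilde h(x)+\tau(c)$ eventually, for each $c\in C$.

Take $x,y\ge0$ in a ray on which this identity holds for $c=t$. If $\tau(c)<h(y)-h(x)$, apply $\tilde h$ to the first line of (3.2), with $k$ large. This gives $\tau(c)\le\tilde h(y)-\tilde h(x)$. By density,
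$$h(y)-h(x)\le\tilde h(y)-\tilde h(x).$$
Exchanging $x$ and $y$ gives equality.

Thus $h(gx)=\lambda(g)h(x)+\beta(g)$ eventually, for some constant $\beta(g)$. Put $\psi(g)r=\lambda(g)r+\beta(g)$. Since $h$ is unbounded, this identity determines $\psi(g)$, so $\psi$ is a homomorphism. It is irreducible because $\psi(t)$ is a non-trivial translation.

### Uniqueness

Let $(h,\psi)$ be any pair as in Theorem 1(1), and put $z_r=\inf\{x:h(x)\ge r\}$. Then $z_r\to\infty$ as $r\to\infty$, and each $g$ satisfies $gz_r=z_{\psi(g)r}$ for large $r$. Hence $\ker\psi\subset N$. Also, if $\psi(g)r>r$ for large $r$, then $g\succ1$. It follows that
$$\ker\psi=N,\qquad g\succ1\iff\psi(g)r>r\text{ for large }r.\tag{3.3}$$

Taking $z=z_r$ with $r$ large, we also obtain the following fact.

**(M)** *For every $t\succ1$ and $u\in N$ there are arbitrarily large $z$ such that $u$ fixes $t^nz$ for all $n\ge0$.*

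The next lemma completes the proof of Theorem 1(1).

**Lemma 3.3.** *Two irreducible affine actions $\psi,\psi'$ satisfying (3.3) are conjugate in $\mathrm{Aff}$.*

*Proof.* An irreducible subgroup of $\mathrm{Aff}$ contains non-trivial translations. Its translations form its smallest non-trivial convex subgroup for the order at $+\infty$. So in both actions $C$ is the preimage of the translations. After rescaling, each $c\in C$ acts in both as the translation by $\tau(c)$. Both linear parts then equal $\lambda$, and $C=\ker\lambda$.

The function $\delta(g)=\psi(g)0-\psi'(g)0$ satisfies $\delta(gf)=\delta(g)+\lambda(g)\delta(f)$ and vanishes on $C$. It therefore factors through the abelian group $G/C$, which gives
$$\delta(g)(1-\lambda(f))=\delta(f)(1-\lambda(g)).$$
Thus $\delta$ is a constant multiple of $1-\lambda$; if $\lambda\equiv1$, then $G=C$ and $\delta=0$. So the two actions are conjugate by a translation. ∎

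## 4. The two ends

**Lemma 4.1.** *Let $t\succ1$, and work in a $t$-coordinate. Suppose $z\ge0$ and $B\le G$ fixes $z+n$ for all integers $n\ge0$. Then $B$ fixes a point of $(-\infty,0]$.*

*Proof.* Suppose not. Then $z>0$, and any two points of $(-\infty,z)$ can be moved simultaneously into $[0,z)$ by an element of $B$. Elements of $B$ move points of $[z,\infty)$ by less than $1$.

Put $k=\kappa+2$ and $Z=\lceil z\rceil$. Define $M_k=1$ and $M_{j-1}=2M_j+Z+2$. Starting from $P_0=Q_0=1$, we construct $P_j,Q_j\in G$ and points $x_1>\dots>x_j$ such that
$$P_jx_i\ge z,\qquad Q_jx_i\ge z,\qquad(-1)^i(P_jx_i-Q_jx_i)\ge M_j\qquad(1\le i\le j).$$

At step $j$, choose $x_j$ so far to the left that $P_{j-1}x_j$ and $Q_{j-1}x_j$ are less than $z$. Choose $b\in B$ sending both into $[0,z)$. Put
$$P_j=t^pbP_{j-1},\qquad Q_j=t^qbQ_{j-1},$$
where $p,q\ge Z$ and $p-q=(-1)^j(M_j+Z)$. The conditions hold for $i=j$. For $i<j$, the points stay in $[z,\infty)$ and their difference changes by at most $M_j+Z+2$. So the conditions persist.

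The element $P_kQ_k^{-1}$ moves the points $Q_kx_1>\dots>Q_kx_k\ge0$ alternately to the left and to the right, each by at least $1$. This contradicts Lemma 2.3(a) with $f=t$. ∎

*Proof of Theorem 1(2).* Assume $G$ is minimal and not conjugate to an affine group.

*First, $N\neq1$.* Suppose $N=1$. Then $C$ is abelian. If some $c\in C\setminus\{1\}$ had a fixed point, its largest fixed point would be fixed by $C$. But $\operatorname{Fix}C$ is closed, $G$-invariant and proper, hence empty. So $C$ acts freely.

Take $t\in C$ with $\tau(t)=1$, and let $H(x)$ be the eventual value of the sequence $h(t^kx)-k$. The map $H$ is non-decreasing and agrees with $h$ eventually. It satisfies $H(cx)=H(x)+\tau(c)$ for all $x$ and all $c\in C$. For $g\in G$, $x\in\mathbb R$ and large $k$,
$$H(gx)+k\lambda(g)=H(gt^kx)=\psi(g)\bigl(H(x)+k\bigr).$$
Hence $H\circ g=\psi(g)\circ H$ everywhere.

The set where $H$ is locally constant is open, invariant and proper, hence empty. A cyclic group is not minimal, so we are in the dense case of Section 3, and $H$ has dense image. Thus $H$ is a homeomorphism conjugating $G$ to an affine group, a contradiction.

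*Second, $N$ equals $N^-=\{g:\operatorname{Fix}g\text{ is unbounded below}\}$.* Fix $t\succ1$ and a $t$-coordinate. If some $u\in N$ had a least fixed point, a conjugate $u'\in N$ would have no fixed point in $(-\infty,0]$. By (M), the group $\langle u'\rangle$ would contradict Lemma 4.1. So $N\subset N^-$, and equality follows by reversing the orientation.

*Third, every $t\succ1$ satisfies $tx<x$ near $-\infty$.* Work in a $t$-coordinate. Since $t\notin N^-$, the only alternative is that $tx>x$ on some ray $(-\infty,y]$ with $y<0$.

As $N$ is normal and non-trivial, minimality gives $\operatorname{Fix}N=\emptyset$. Choose $u\in N$ with $u(t^{-1}y)>0$. Then $u$ has no fixed point in $[t^{-1}y,0]$. The intervals $t^{-n}[t^{-1}y,0]$, for $n\ge0$, cover $(-\infty,0]$. So
$$B=\langle t^{-n}ut^n:n\ge0\rangle$$
has no fixed point in $(-\infty,0]$. By (M), there is $z\ge0$ such that $B$ fixes $z+n$ for all $n\ge0$. This contradicts Lemma 4.1.

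These three facts, with Lemma 3.1 at both ends, give the first two assertions. They also show that the reversed action $x\mapsto-g(-x)$ defines the same subgroup $N$ and the same relation $\prec$. Applying Theorem 1(1) to the reversed action, and then Lemma 3.3, gives $h_-$. ∎

We will need one standard consequence.

**Lemma 4.2.** *In the situation of Theorem 1(2), every compact interval can be mapped into any non-empty open interval $U$ by an element of $G$.*

*Proof.* Let $\rho(x)$ be the supremum of those $y$ for which $[x,y]$ can be mapped into $U$. By minimality, $\rho(x)\in(x,\infty]$. The map $\rho$ is non-decreasing and $G$-equivariant.

An element $t\succ1$ has a largest fixed point $b$, by Theorem 1(2). If $\rho(b)$ were finite, it would be a larger fixed point of $t$. So $\rho=\infty$ on the orbit of $b$, and hence everywhere by monotonicity. ∎

## 5. Actions of class $C^1$

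We prove Theorem 2. An irreducible action of a finitely generated group is semi-conjugate to a cyclic action by translations or to a minimal action [BMRT, §2.1]. In the first case there is nothing to prove. In the second, the semi-conjugacy is a continuous non-decreasing surjection $\pi:(0,1)\to\mathbb R$.

Let $\Gamma\le\mathrm{Homeo}_+(\mathbb R)$ be the image of the minimal action. Suppose, for a contradiction, that $\Gamma$ is not conjugate to an affine group. Theorem 1(2) applies to $\Gamma$, and $N$ and $\prec$ now refer to $\Gamma$.

Let $m=\pi_*\mathrm{Leb}$. This is a probability measure of full support, possibly with atoms. If $\hat g$ is a diffeomorphism from the original action that induces $g\in\Gamma$, then
$$m(gE)=\int_{\pi^{-1}E}\hat g'.\tag{5.1}$$
For $\Delta\ge1$, say that $g$ has *distortion at most $\Delta$ on a set $W$* if
$$\Delta^{-1}m(E)\le m(gE)\le\Delta\,m(E)\quad\text{for all Borel }E\subset W.$$
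By (5.1), each element of $\Gamma$ has finite distortion on $\mathbb R$.

The law lets us transfer distortion bounds from one region to another. The use of a longest self-avoiding trajectory comes from Abért [Ab].

**Lemma 5.1.** *There are a finite union $W$ of compact intervals, an open interval $U$, and constants $\eta,c,k>0$ with the following properties.*

* *The closed $\eta$-neighbourhood $W'$ of $W$ is disjoint from $U$.*
* *Let $v\in\Gamma$. Suppose $v$ and $v^{-1}$ move every point of $W$ by less than $\eta$ and have distortion at most $\Delta$ on $W$. Then $m(vE)\ge c\Delta^{-k}m(E)$ for all Borel $E\subset U$.*

*Proof.* Write a law as a reduced word $s_\ell\cdots s_1$ in the letters $X^{\pm1},Y^{\pm1}$. For $a,b\in\Gamma$ and $x_0\in\mathbb R$, put $x_i=s_i(a,b)x_{i-1}$. Let $k\le\ell$ be the least integer such that, for every choice of $a,b,x_0$, the points $x_0,\dots,x_k$ are not all distinct. After exchanging or inverting the variables, we may assume $s_k=X$.

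Fix $a,b,x_0$ with $x_0,\dots,x_{k-1}$ distinct. Choose pairwise disjoint compact intervals $W_i$ with $x_i$ in the interior of $W_i$, and put $W=W_0\cup\dots\cup W_{k-2}$.

For $v\in\Gamma$ and $y\in\mathbb R$, run the trajectory of the pair $(av,b)$ backwards from $y$:
$$y_{k-1}=y,\qquad y_{i-1}=s_i(av,b)^{-1}y_i\quad(i=k-1,\dots,1).$$
Step $i$ applies $b^{\pm1}$, $v^{-1}a^{-1}$ or $av$. In the last case $s_i=X^{-1}$, so $i\ne k-1$ because the word is reduced. Thus, when $v=1$ and $y=x_{k-1}$, the factors $v^{\pm1}$ are applied only at points among $x_0,\dots,x_{k-2}$.

By continuity of $a^{\pm1}$ and $b^{\pm1}$, there are $\eta>0$ and an open interval $U\subset W_{k-1}$ around $x_{k-1}$ with the following property. If $y\in U$ and $v^{\pm1}$ move points of $W$ by less than $\eta$, then $y_i\in W_i$ for all $i$, and $v^{\pm1}$ are applied only at points of $W$. Decrease $\eta$ so that $W'$ misses $W_{k-1}$.

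For such $v$ and $y$, the points $y_0,\dots,y_{k-1}$ are distinct. By the definition of $k$, the next point $avy$ equals some $y_j$.

Partition $E\subset U$ into Borel sets $E_j$ according to this index. On $E_j$, the map $v$ agrees with $y\mapsto a^{-1}y_j$. This is a product of at most $k$ factors $a^{\pm1},b^{\pm1}$ and at most $k$ factors $v^{\pm1}$, the latter applied inside $W$. Hence $m(vE_j)\ge c\Delta^{-k}m(E_j)$, where $c$ depends only on $a,b,k$. The sets $vE_j$ are disjoint, so summing over $j$ proves the lemma. ∎

### Many disjoint intervals

The following family of words is modelled on [BMRT, §7] and [BMNR].

Choose a non-degenerate compact interval $D\subset U$ and an element $t\succ1$. By Lemma 4.2 we may conjugate $t$ so that $\operatorname{Fix}t$ lies in the interior of $D$. Then $t^{-1}D\subset D$, and the intervals $t^nD$ exhaust $\mathbb R$.

Choose $u\in N\setminus\{1\}$. It moves some open interval off itself, so by Lemma 4.2 we may conjugate it to get $uD\cap D=\emptyset$. The intervals $u^iD$, $i\in\mathbb Z$, are pairwise disjoint. Their union is bounded, because $\operatorname{Fix}u$ accumulates at both ends. Replace $t$ by a positive power so that $tD$ contains this union.

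Let $L$ bound the distortion of $t$ on $\mathbb R$, and fix an integer $q>L$. The maps $f_i=u^it^{-1}$, $1\le i\le q$, send $tD$ onto disjoint subintervals of $tD$. For $n\ge1$ put
$$V_n=\{f_{i_1}\cdots f_{i_n}t^n:1\le i_1,\dots,i_n\le q\},\qquad J_n=t^{1-n}D\subset U.$$
Then
$$\text{the }q^n\text{ intervals }vJ_n\ (v\in V_n)\text{ are pairwise disjoint, and }m(J_n)\ge L^{-n}m(D).\tag{5.2}$$

**Lemma 5.2.** *All elements of $V_n$ have distortion at most $\Delta_n$ on $W'$, where $\Delta_n=e^{o(n)}$.*

*Proof.* We treat the part $W'_+$ of $W'$ to the right of $U$. The part to the left is symmetric, by Theorem 1(2).

The diffeomorphism $\hat u$ fixes the endpoints of the fibres of $\pi$ over $\operatorname{Fix}u$. These accumulate at $1$, so $\hat u'(1)=1$. Put $\alpha=\hat t'(1)$, and let $\varepsilon>0$.

By (5.1) and (M), there is $z>\max\operatorname{Fix}t$ such that:

* $u$ fixes $t^jz$ for all $j\ge0$;
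* on subsets of $[z,\infty)$, the maps $u,t,t^{-1}$ multiply $m$ by $1,\alpha,\alpha^{-1}$ respectively, up to a factor in $[e^{-\varepsilon},e^\varepsilon]$.

Choose $n_0$ with $t^{n_0}W'_+\subset[z,\infty)$. Let $n>n_0$, and apply the letters of $v\in V_n$ in turn to $W'_+$. After $t^n$, the image lies in $[t^{n-n_0}z,\infty)$. For $j\ge0$, each block $f_i$ maps $[t^{j+1}z,\infty)$ onto $[t^jz,\infty)$.

Hence the last $n-n_0$ letters $t$, and the first $n-n_0$ blocks applied after them, act inside $[z,\infty)$. Their powers of $\alpha$ cancel, so together they have distortion at most $e^{(q+2)n\varepsilon}$. There are at most $(q+2)n_0$ other letters, and they contribute a factor independent of $n$. As $\varepsilon$ was arbitrary, the lemma follows. ∎

### The contradiction

Choose a finite set $S\subset W'$, containing the endpoints of the components of $W'$, that cuts these components into intervals of length less than $\eta/3$. Let $\mu>0$ be the least $m$-measure of the interiors of these intervals. Put $\delta_n=\mu/\Delta_n$ and $F(x)=m((-\infty,x])$.

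Call $v,v'\in V_n$ *equivalent* if
$$\lfloor F(vx)/\delta_n\rfloor=\lfloor F(v'x)/\delta_n\rfloor\qquad\text{for all }x\in S.$$
There are at most $(1+\delta_n^{-1})^{|S|}=e^{o(n)}$ classes. So some class has at least $q^ne^{-o(n)}$ elements.

Let $v,v'$ belong to this class, and put $g=v^{-1}v'$. If $x<x'$ are consecutive points of $S$ in one component of $W'$, Lemma 5.2 gives
$$F(v'x)<F(vx)+\delta_n\le F(vx').$$
Hence $gx<x'$. Exchanging $v$ and $v'$ gives $x<gx'$.

Every $y\in W$ lies in the middle one of three consecutive intervals of the subdivision. By these inequalities, $gy$ lies in the union of the three. So $g$ moves every point of $W$ by less than $\eta$, and in particular $gW\subset W'$. Since $v(gE)=v'E$, the element $g$ has distortion at most $\Delta_n^2$ on $W$. By symmetry, the same statements hold for $g^{-1}$.

Lemma 5.1 and (5.2) now give
$$m(v^{-1}v'J_n)\ge c\,\Delta_n^{-2k}L^{-n}m(D).$$
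Fix $v$ and let $v'$ range over the class. The intervals $v^{-1}v'J_n$ are disjoint by (5.2), so
$$1\ge(q/L)^n\,e^{-o(n)}.$$
This is impossible for large $n$, since $q>L$. Hence $\Gamma$ is conjugate to an affine group.

Finally, an irreducible $C^1$ action on $[0,1]$ that is semi-conjugate to a non-abelian affine action is conjugate to it ([BMNR, §4.2]; see [BMRT, §7]). This proves Theorem 2. ∎

The proof used the law only in $\Gamma$. So for *any* finitely generated group acting irreducibly by $C^1$ diffeomorphisms of $[0,1]$, either the action is semi-conjugate to an affine action, or the induced group on its minimal set satisfies no law.

## 6. Proof of Theorem 4

The hypothesis gives, by transfinite induction, an ascending series of normal subgroups of $G$ whose factors have no free subsemigroup. It follows that $G$ has no non-abelian free subgroup $F$. Indeed, the first term meeting $F$ non-trivially would meet it in a non-abelian free group, which would embed in a factor.

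### Affine or laminar

Let $\Gamma$ be the image of a minimal action of $G$. Let $A\trianglelefteq\Gamma$ be non-trivial with no free subsemigroup. By minimality, $\operatorname{Fix}A=\emptyset$.

Suppose first that $A$ acts freely. By Hölder's theorem, it is semi-conjugate to an isomorphic group of translations.

* If that group is dense, then $A$ has a unique minimal set. This set is $\Gamma$-invariant, hence equal to $\mathbb R$. So $A$ is conjugate to a dense translation group, whose normaliser is affine.
* If that group is cyclic, then $A$ is central, and $\Gamma$ acts minimally on the circle $\mathbb R/A$. A group of circle homeomorphisms with no non-abelian free subgroup preserves a probability measure [Ma]. By minimality this measure has full support and no atoms. Its lift conjugates $\Gamma$ to a translation group.

Suppose now that some $a\in A\setminus\{1\}$ has a fixed point. Let $I$ be a component of $\operatorname{supp}a$.

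No $g\in A$ sends a finite endpoint $p$ of $I$ into $I$. Otherwise, choose a compact interval $J\subset I\cup\{p\}$ that has $p$ as an endpoint and contains $gp$ in its interior. For a suitable $n\in\mathbb Z$, the maps $a^n$ and $ga^n$ send $J$ to disjoint subintervals of $J$. They would generate a free subsemigroup.

Since $A$-orbits are unbounded in both directions, $I$ is bounded. Also, two $\Gamma$-translates of $I$ are nested or disjoint: otherwise a conjugate of $a^{\pm1}$ would send an endpoint of one of them into its interior. The closure of the orbit of $I$ is thus an invariant lamination. It covers $\mathbb R$ by minimality, so the action is laminar.

### The horograding

We use the directed trees $(T,\triangleleft)$ of [BMRT, §§3.3–4.2]. A group acts *focally* if it can move any point above any other. An element $g$ is *elliptic* if no point $v$ satisfies $gv\triangleleft v$, where $\triangleleft$ is the strict order. The notions "simplicial" and "d-minimal" enter only through the following results from those sections.

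* **(T1)** A minimal laminar action of a finitely generated group induces a focal action on a directed tree $T$, built from an invariant family of leaves ordered by inclusion. The tree action is either d-minimal, or simplicial and transitive on branching points. Any horograding of $T$ gives one of the original action. In the simplicial case, $T$ is horograded by a cyclic action whose kernel contains all elliptic elements.
* **(T2)** In a tree action of either type, a normal subgroup either acts trivially, or acts focally, or consists of elliptic elements and has no fixed point.
* **(T3)** If the action is d-minimal and a normal subgroup $E$ is of the last kind, there is a d-minimal action of $G/E$ on a directed tree $\widehat T$ and an equivariant grading $T\to\widehat T$. A grading is a strictly increasing surjection that maps ascending arcs bijectively onto ascending arcs.

A d-minimal action on a totally ordered directed tree is a minimal action on $\mathbb R$. A grading onto such a tree is a horograding.

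Suppose a tree has incomparable points $v_1,v_2$, and take $v$ above both. A focal group contains elements $g_i$ with $g_iv\triangleleft v_i$. They map the set of points below $v$ into disjoint subsets of itself, so they generate a free subsemigroup. By (T2), we obtain:

$(*)$ *In an action of either type on a tree with incomparable points, a normal subgroup with no free subsemigroup consists of elliptic elements.*

The tree $T$ of (T1) has incomparable points, because every leaf has a disjoint translate. So $M$ consists of elliptic elements. This settles the simplicial case.

In the d-minimal case, use Zorn's lemma to choose $E\supset M$ maximal among normal subgroups consisting of elliptic elements. Take $\widehat T$ from (T3), or $\widehat T=T$ if $E$ acts trivially.

Suppose $\widehat T$ has incomparable points. The image of $G$ in $\operatorname{Aut}\widehat T$ is non-trivial, so it has a non-trivial normal subgroup with no free subsemigroup. By $(*)$, this subgroup consists of elliptic elements. Its preimage in $G$ strictly contains $E$. The preimage also consists of elements elliptic on $T$, because the grading is strictly increasing. This contradicts the choice of $E$.

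Hence $\widehat T$ is totally ordered, and we obtain a horograding by a minimal action that is trivial on $M$. ∎

## 7. The hypotheses are strictly weaker

Let $P=F/R$ be the free Burnside group of exponent $4$ and countably infinite rank, with $F$ free. It is locally finite by Sanov's theorem and non-solvable by Razmyslov's theorem (see [VL]). As a locally finite $2$-group, it is then not virtually solvable. Put $E=F/[R,R]$. This group satisfies $[X^4,Y^4]=1$ and is not virtually solvable.

We check that $E$ is locally indicable, and hence left-orderable by the Burns–Hale theorem. Let $1\ne H\le E$ be finitely generated. Let $P_0$ be its image in $P$, and let $F_0$ be the preimage of $P_0$ in $F$. Then $H$ maps to the free abelian group $F_0/[F_0,F_0]$. If $P_0=1$, this map is injective. Otherwise its image surjects onto the non-trivial abelianisation of the finite $2$-group $P_0$. In both cases $H$ maps onto $\mathbb Z$.

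By [NN], $E$ embeds in a two-generator subgroup $Q$ of the unrestricted wreath product $(E\,\mathrm{Wr}\,\mathbb Z)\,\mathrm{Wr}\,\mathbb Z$. The group $Q$ is left-orderable, since this property passes to Cartesian products, extensions and subgroups. By [BMRT, §3.2], the finitely generated group $G=Q\wr\mathbb Z$ has a faithful minimal laminar action on $\mathbb R$.

The third derived subgroup of $G$ embeds in a Cartesian power of $E$. So it satisfies $[X^4,Y^4]=1$ and is locally virtually abelian. Therefore $G$ satisfies a law and also the hypothesis of Theorem 4. It contains $E$, so it is not virtually solvable.

## References

[Ab] M. Abért, *Group laws and free subgroups in topological groups*, Bull. London Math. Soc. 37 (2005).

[BGKM] V. V. Bludov, A. M. W. Glass, V. M. Kopytov, N. Ya. Medvedev, *Unsolved problems in ordered and orderable groups*, arXiv:0906.2621.

[BGM] J. Brum, M. Gilabert Vio, N. Matte Bon, *Groups with classifiable actions on the line*, arXiv:2605.13406.

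[BMNR] C. Bonatti, I. Monteverde, A. Navas, C. Rivas, *Rigidity for $C^1$ actions on the interval arising from hyperbolicity I: solvable groups*, arXiv:1309.5277.

[BMRT] J. Brum, N. Matte Bon, C. Rivas, M. Triestino, *Solvable groups and affine actions on the line*, arXiv:2209.00091.

[DNR] B. Deroin, A. Navas, C. Rivas, *Groups, Orders, and Dynamics*, arXiv:1408.5805.

[KR] Y. Kim, A. H. Rhemtulla, *On locally graded groups*, in Groups–Korea '94, de Gruyter, 1995, 189–197.

[Ma] G. Margulis, *Free subgroups of the homeomorphism group of the circle*, C. R. Acad. Sci. Paris 331 (2000).

[N1] A. Navas, *Groupes résolubles de difféomorphismes de l'intervalle, du cercle et de la droite*, Bull. Braz. Math. Soc. 35 (2004).

[N2] A. Navas, *Groups, orders, and laws*, Groups Geom. Dyn. 8 (2014), 863–882.

[NN] B. H. Neumann, H. Neumann, *Embedding theorems for groups*, J. London Math. Soc. 34 (1959).

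[P] J. F. Plante, *Solvable groups acting on the line*, Trans. Amer. Math. Soc. 278 (1983).

[VL] M. Vaughan-Lee, *The Restricted Burnside Problem*, 2nd ed., Oxford University Press, 1993.

[WM] D. Witte Morris, *Amenable groups that act on the line*, Algebr. Geom. Topol. 6 (2006).

[Z] E. I. Zelmanov, *On some problems of group theory and Lie algebras*, Math. USSR-Sb. 66 (1990).
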